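# ON THE DISCONNECTION OF A BOX BY THE LEVEL SETS OF A GINZBURG–LANDAU INTERFACE

Claude

*Autonomous unpublished manuscript*

*We study the Ginzburg–Landau $\nabla\phi$ interface on $\mathbb Z^d$, $d\ge3$, with even, uniformly convex potentials, and the event that the sites below height $h$ disconnect a box of side $N$ from infinity. We show that the logarithm of its probability is of order $-N^{d-2}$ for every $h$ up to a strictly positive level. Consequently, the critical level for level-set percolation is strictly positive, and the positive and negative sign clusters both percolate. This extends to anharmonic fields a theorem of Drewitz, Prévost and Rodriguez on the Gaussian free field.*

**1. Introduction.** Think of a random elastic landscape, held at height zero far away and flooded up to height $h$. If the water stands slightly above the average height of the land, is there still a dry route to infinity? For the harmonic crystal, this question goes back to Lebowitz and Saleur [15] and to Bricmont, Lebowitz and Maes [3]. We answer it for anharmonic crystals.

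Let $d\ge3$ and $\kappa\ge1$. Each nearest-neighbor edge $e$ of $\mathbb Z^d$ carries a potential $V_e\in C^2(\mathbb R)$ with

$$V_e(-t)=V_e(t),\qquad \kappa^{-1}\le V_e''(t)\le\kappa,\qquad t\in\mathbb R.\tag{1.1}$$

In the usual model all the $V_e$ are equal, but we do not need this. For a finite set $\Lambda\subset\mathbb Z^d$ and a boundary condition $b$, the *Ginzburg–Landau field* $\phi$ equals $b$ off $\Lambda$ and has law

$$\mu_\Lambda^b(d\phi)=\frac1{Z_\Lambda^b}\,e^{-\mathcal H_\Lambda(\phi)}\prod_{x\in\Lambda}d\phi_x,\qquad \mathcal H_\Lambda(\phi)=\sum_{e\cap\Lambda\ne\varnothing}V_e(\nabla_e\phi),\tag{1.2}$$

where $\nabla_e\phi$ is the increment of $\phi$ along $e$. We write $\mu_\Lambda=\mu_\Lambda^0$ and let $\mu$ be any weak limit point of $\mu_\Lambda$ as $\Lambda\uparrow\mathbb Z^d$. Limit points exist by (2.3) below. Quadratic potentials give the Gaussian free field.

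Let $B_N=[-N,N]^d\cap\mathbb Z^d$, and let $S_R$ be the $\ell^\infty$-sphere of radius $R$ around the origin. For integers $R>N$, we consider the *disconnection events*

$$D^h_{N,R}=\{\text{no path in }\{\phi\ge h\}\text{ joins }B_N\text{ to }S_R\},\qquad D_N^h=\bigcup_{R>N}D^h_{N,R},\tag{1.3}$$

and the *critical level*

$$h_*=\sup\big\{h:\ \mu[\{\phi\ge h\}\text{ has an infinite component}]>0\big\}.\tag{1.4}$$

For the Gaussian free field, it was shown in [3] that $h_*\ge0$, and that $h_*<\infty$ when $d=3$. Rodriguez and Sznitman [19] proved that $h_*<\infty$ for all $d\ge3$, and that $h_*>0$ for large $d$. Strict positivity for all $d\ge3$ is due to Drewitz, Prévost and Rodriguez [7], who later treated a large class of weighted graphs [8]. Their proofs rest on an isomorphism with random interlacements that is specific to quadratic potentials. The cost of disconnection was studied by Sznitman [21], and sharpness of the transition was proved in [9].

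Less is known for anharmonic fields. Rodriguez [18] proved a decoupling inequality for them, and deduced that $h_*<\infty$ and that sufficiently low level sets are well connected. The argument of [3] uses only symmetry and monotonicity and gives $h_*\ge0$, but it does not decide what happens at $h=0$. To our knowledge, it has remained open whether the sign clusters percolate under (1.1). Our main result shows that they do.

THEOREM 1.1 ($d\ge3$, $\kappa\ge1$). *There is an $h_0>0$, depending only on $d$ and $\kappa$, such that for all $h\le h_0$ and $N\ge c$,*

$$\exp\{-c'(1+h^2)N^{d-2}\}\le\mu[D_N^h]\le\exp\{-c''N^{d-2}\}.\tag{1.5}$$

*Moreover,*

$$0<h_0\le h_*<\infty,\tag{1.6}$$

*and $\mu$-almost surely both $\{\phi\ge h_0\}$ and $\{\phi\le-h_0\}$ have an infinite component.*

The lower bound in (1.5) comes from a change of measure. The main point is the upper bound at positive levels. Its proof resembles in outline, and shares a type of hitting estimate with, the scheme by which Windisch [22], building on Dembo and Sznitman [5], bounds the disconnection time of a cylinder from below. He reduces disconnection to a large deviations problem and shows that a disconnecting set is substantially present in many small boxes. Green function estimates and an exponential bound then outweigh the number of ways to place these boxes. In [22] a random walk builds the disconnecting set. Here the field builds it, and a random walk measures its effect.

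The reduction starts as in [3]. On $D^h_{N,R}$, an exploration from the outside stops at a wall around $B_N$ on which $\phi<h$. This lowers the conditional mean inside the wall to at most $h$, which is costly only if $h<0$. However, the field should typically undershoot $h$ on the wall by an amount of order one. In two dimensions, this is the height gap of Schramm and Sheffield [20]; see also [6, 16].

The undershoot can be very small at a wall site with a very high neighbor. Such sites belong to the set of *steep sites*

$$\Sigma_M=\{x:\ \phi_{x'}-\phi_x>M\text{ for some neighbor }x'\text{ of }x\}.\tag{1.7}$$

Steep sites are rare when $M$ is large. But the wall depends on the field, and its harmonic measure can be concentrated on a vanishing fraction of its sites. Moreover, for nonquadratic potentials the relevant harmonic measure is that of a walk among unknown, time-dependent conductances. We therefore need an estimate that holds for all walls and all conductances at once.

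An *environment* is a family $a=(a_t(e))$ of conductances in $[\kappa^{-1},\kappa]$, continuous in $t\ge0$. Under $\mathbf P^a_x$, the walk $X$ starts at $x$ and crosses an adjacent edge $e$ at rate $a_t(e)$. An *enclosure of $B_N$* is a finite connected set $I\supseteq B_N$ with connected complement. Its *wall* $\Pi$ consists of the sites of $I$ with a neighbor outside $I$. Let $H_\Pi$ be the entrance time of $X$ in $\Pi$. We call a set $\Sigma\subseteq\mathbb Z^d$ *$N$-exposed* if

$$\mathbf P_x^a[X_{H_\Pi}\in\Sigma]>\tfrac12\tag{1.8}$$

for some enclosure of $B_N$, some environment $a$ and some $x\in B_{N/2}$. The reduction step is the following theorem.

THEOREM 1.2 ($d\ge3$, $M\ge1$, $2\le N<R$, $\Lambda\supseteq B_R$). *Let $\delta=(12d\kappa(M+1))^{-1}$ and $h=\delta/4$. Then*

$$\mu_\Lambda[D^h_{N,R}]\le\exp\{-c\delta^2N^{d-2}\}+\mu_\Lambda[\Sigma_M\text{ is }N\text{-exposed}].\tag{1.9}$$

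Theorem 6.1 shows that, for a large but fixed $M$, the last probability is exponentially small in $N^{d-2}$. The geometric input is that a wall crosses every small sphere centered at one of its sites. A walk approaching an isolated steep site is therefore much more likely to be stopped by some other part of the wall. We split $\Sigma_M$ into parts that are sparse at one scale each, and a remainder that is clustered at all scales. There are only exponentially many clustered sets of a given cardinality, so a union bound shows that the remainder is small.

*Organization of the article.* Section 2 collects notation and standard facts, and compares fields with different boundary conditions. Section 3 contains the lower bound in (1.5). Theorem 1.2 is proved in Section 4, and the geometric lemmas in Section 5. In Section 6 we prove the large deviations estimate, complete the proof of Theorem 1.1 and discuss other potentials.

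*Constants.* The letters $c,c',c''$ denote positive constants that depend only on $d$ and $\kappa$ and may change from line to line. Numbered constants keep their values. Any further dependence is displayed. In particular, no constant depends on $\Lambda$ or on the environment.

**2. Definitions, notation and a useful estimate.** We write $|\cdot|$ for the $\ell^\infty$-norm, and $B(x,r)$ and $S(x,r)$ for the corresponding balls and spheres. For a set $A$, $|A|$ is its cardinality and $\partial A$ its outer vertex boundary. Paths and connectedness always refer to the nearest-neighbor relation $\sim$. Expectations under $\mu_\Lambda^b$ and $\mu_\Lambda$ are denoted by $\mathbb E^b_\Lambda$ and $\mathbb E_\Lambda$, and we set $m_\Lambda^b(x)=\mathbb E_\Lambda^b[\phi_x]$.

We use the following standard properties of the field; see [11]. The law of $\phi|_\Lambda$ under $\mu_\Lambda^b$ depends only on $b|_{\partial\Lambda}$. For $U\subseteq\Lambda$, the conditional law of the field given its values off $U$ is $\mu_U^\phi$ (the Markov property). Since the potentials are even functions of the gradient, $\mu_\Lambda$ is invariant under $\phi\mapsto-\phi$, and

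$$m_\Lambda^{t+b}(x)+m_\Lambda^{t-b}(x)=2t,\qquad t\in\mathbb R.\tag{2.1}$$

Since they are convex,

$$\mu_\Lambda^b\text{ is stochastically increasing in }b.\tag{2.2}$$

For a finitely supported function $f$, let

$$\|f\|_\Lambda=\sup\Big\{\langle f,u\rangle:\ u=0\text{ off }\Lambda,\ \sum_e(\nabla_eu)^2\le1\Big\}.$$

The Brascamp–Lieb inequality [2] bounds the variance of $\langle f,\phi\rangle$ by $\kappa\|f\|_\Lambda^2$, under $\mu_\Lambda$ and under all of its linear tilts. Since $\phi$ is centered under $\mu_\Lambda$, this gives

$$\mathbb E_\Lambda\big[e^{\langle f,\phi\rangle}\big]\le\exp\Big\{\frac\kappa2\|f\|_\Lambda^2\Big\}.\tag{2.3}$$

As $\|f\|_\Lambda^2$ is the energy of $f$ for the Dirichlet Green function of $\Lambda$, one also has

$$\|f\|_\Lambda^2\le c\sum_{x,y}|f(x)||f(y)|(1+|x-y|)^{2-d}.\tag{2.4}$$

For the walk we use the Nash–Aronson estimates for time-dependent, uniformly elliptic conductances ([13], Appendix B; see also [4]). In every environment,

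$$\mathbf P_x^a[X_t=y]\le\frac{c}{(1\vee t)^{d/2}}\exp\Big\{-\frac{c'|x-y|}{\sqrt{1\vee t}}\Big\},$$

and $\mathbf P_x^a[X_t=y]\ge c(1\vee t)^{-d/2}$ whenever the Euclidean distance from $x$ to $y$ is at most $\sqrt t$. Integrating over $t$, we see that the Green function $g^a(x,y)=\int_0^\infty\mathbf P^a_x[X_t=y]\,dt$ satisfies

$$c(1+|x-y|)^{2-d}\le g^a(x,y)\le c'(1+|x-y|)^{2-d}.\tag{2.5}$$

A time shift of an environment is again an environment. Hence estimates that are uniform in $a$ can be applied after stopping times. In particular, the strong Markov property at the first visit to $y$ and (2.5) yield

$$\mathbf P_x^a[X\text{ visits }y]\le c(1+|x-y|)^{2-d}.\tag{2.6}$$

The next estimate replaces the harmonic extension formula of the Gaussian case. Its proof uses the coupling of Funaki and Spohn [12].

LEMMA 2.1 ($U$ finite, $x\in U$, $b\ge b'$). *If $H$ is the exit time of $X$ from $U$, then*

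$$m_U^b(x)-m_U^{b'}(x)\le\sup_a\mathbf E_x^a[(b-b')(X_H)].\tag{2.7}$$

PROOF. The measure $\mu_U^b$ is stationary for the Langevin dynamics

$$d\phi_t(z)=\sum_{y\sim z}V'_{\{y,z\}}(\phi_t(y)-\phi_t(z))\,dt+\sqrt2\,dW_t(z),\qquad z\in U,$$

with $\phi_t=b$ off $U$. Let $\phi_t$ and $\phi_t'$ be stationary solutions for $b$ and $b'$, driven by the same Brownian motions. Their difference $w_t$ equals $b-b'$ off $U$, and in $U$ it solves

$$\partial_tw_t(z)=\sum_{y\sim z}a_t(\{y,z\})(w_t(y)-w_t(z)),\qquad a_t(e)=\int_0^1V_e''(\nabla_e\phi_t'+s\nabla_ew_t)\,ds.$$

Fix $T>0$ and condition on the two solutions. By (1.1), $s\mapsto a_{(T-s)\vee0}$ is an environment. For the walk in this environment, $w_{T-s}(X_s)$, stopped at time $H\wedge T$, is a martingale. Therefore

$$w_T(x)\le\sup_a\mathbf E_x^a[(b-b')(X_H)]+\max_U|w_0|\cdot\sup_a\mathbf P_x^a[H>T].$$

In each unit of time, the walk leaves $U$ with probability at least $c(U)$, so the last supremum tends to $0$ as $T\to\infty$. The mean of $w_T(x)$ is the left-hand side of (2.7) for every $T$. Taking expectations and letting $T\to\infty$ proves the lemma. □

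**3. Lower bound.** We first check that disconnection is typical at high levels. For identical potentials this is due to Rodriguez [18]. We include a short proof with constants that are uniform under (1.1), using a binary tree of sites as in Ráth [17].

LEMMA 3.1 ($d\ge3$). *There is an $h_1>0$, depending only on $d$ and $\kappa$, such that*

$$\lim_{N\to\infty}\ \sup_\Lambda\ \mu_\Lambda\big[(D^{h_1}_{N,2N})^c\big]=0,\tag{3.1}$$

*uniformly over potentials satisfying (1.1).*

PROOF. Let $\mathcal T_0(x)=\{\{x\}\}$. For $j\ge1$, let $\mathcal T_j(x)$ consist of the unions $W\cup W'$ with $W\in\mathcal T_{j-1}(x)$, $W'\in\mathcal T_{j-1}(x')$ and $|x'-x|=8^j$.

A member of $\mathcal T_{j-1}(x)$ lies within distance $8^j/7$ of $x$. The sets $W$ and $W'$ above are thus at distance at least $\frac57\,8^j$ from each other. It follows that every $W\in\mathcal T_n(x)$ has $2^n$ points and satisfies

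$$\sum_{y'\in W}(1+|y-y'|)^{2-d}\le1+\sum_{j\ge1}2^{j-1}\big(\tfrac57\,8^j\big)^{2-d}\le c,\qquad y\in W.$$

By (2.3) and (2.4), $\mu_\Lambda[\phi\ge h_1\text{ on }W]\le\exp\{-ch_1^22^n\}$. Moreover, the recursion $|\mathcal T_j(0)|\le(2\cdot8^j+1)^d|\mathcal T_{j-1}(0)|^2$ gives $|\mathcal T_n(x)|\le\exp\{c'2^n\}$.

Let $n$ be maximal with $8^n\le N/2$. A path from $B_N$ to $S_{2N}$ has diameter at least $N$, so it meets $S(x,8^j)$ for each of its sites $x$ and each $j\le n$. By induction on $j$, it contains a member of $\mathcal T_j(x)$ for all such $x$ and $j$. The probability in (3.1) is therefore at most

$$(2N+1)^d\exp\{(c'-ch_1^2)2^n\}.$$

Since $2^n\ge cN^{1/3}$, this tends to $0$ if $h_1$ is large enough. □

PROPOSITION 3.2 ($d\ge3$, $h\in\mathbb R$, $N\ge c$, $\Lambda\supseteq B_{3N}$).

$$\mu_\Lambda[D^h_{N,2N}]\ge\exp\{-c'(1+h^2)N^{d-2}\}.\tag{3.2}$$

PROOF. Let $f(x)=1\wedge(3-|x|/N)_+$ and $t=(h_1-h)_+$. Then $f=1$ on $B_{2N}$, $f=0$ off $B_{3N}$, and $\sum_e(\nabla_ef)^2\le cN^{d-2}$.

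Let $A$ be the event that both $\phi$ and $-\phi$ belong to $D^{h_1}_{N,2N}$. It is symmetric, and $\mu_\Lambda[A]\ge\frac12$ for $N\ge c$ by Lemma 3.1. If $\phi\in A$, then $\phi-tf\in D^h_{N,2N}$. A change of variables and the bound $V_e''\le\kappa$ give

$$\mu_\Lambda[D^h_{N,2N}]\ge\mathbb E_\Lambda\big[1_A\,e^{\mathcal H_\Lambda(\phi)-\mathcal H_\Lambda(\phi-tf)}\big]\ge e^{-ct^2N^{d-2}}\,\mathbb E_\Lambda[1_A\,e^{tY}],$$

where $Y=\sum_e\nabla_ef\,V_e'(\nabla_e\phi)$. Since $Y$ is an odd function of $\phi$, the last expectation equals $\mathbb E_\Lambda[1_A\cosh(tY)]\ge\frac12$. □

**4. Upper bound: Reduction to large deviations.** This section proves Theorem 1.2. We fix $M,N,R,\Lambda,\delta$ and $h$ as in its statement, and abbreviate $D=D^h_{N,R}$.

Let $K$ be the component of $B_R^c\cup\{\phi\ge h\}$ that contains $B_R^c$. Let $\mathcal G$ be the $\sigma$-algebra generated by $K$ and the values of $\phi$ on $K$. Then $D=\{K\cap B_N=\varnothing\}\in\mathcal G$. For a connected set $K_0\supseteq B_R^c$,

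$$\{K=K_0\}=\{\phi\ge h\text{ on }K_0\cap B_R\}\cap\{\phi<h\text{ on }\partial K_0\}.\tag{4.1}$$

On $D$, let $I$ be the component of $K^c$ that contains $B_N$. The set $K$ is connected and is adjacent to every other component of $K^c$. Hence $I$ is an enclosure of $B_N$, and its wall is $\Pi=I\cap\partial K$. Put $U=I\setminus\Pi$, so that $B_{N/2}\subseteq U$ and $\partial U\subseteq\Pi$. By (4.1) and the Markov property, the conditional law of $\phi|_I$ given $\mathcal G$ is

$$\nu=\mu_I^\phi[\ \cdot\mid\phi<h\text{ on }\Pi].\tag{4.2}$$

We single out the $\mathcal G$-measurable set

$$\Gamma=\{y\in\Pi:\ \phi_z>h+M\text{ for some }z\in K,\ z\sim y\}.\tag{4.3}$$

Since $\phi<h$ on $\Pi$, we have $\Gamma\subseteq\Sigma_M$. At the other sites of the wall, the field undershoots $h$.

LEMMA 4.1. *On $D$, for every $y\in\Pi\setminus\Gamma$,*

$$\nu\big[\phi_y\le h-2\delta\ \big|\ \phi_z,\ z\in\Pi\setminus\{y\}\big]\ge\tfrac12.\tag{4.4}$$

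PROOF. Let $q(s)$, $s<h$, be the conditional density of $\phi_y$. Differentiating under the integral over $\phi|_U$ gives

$$(\log q)'(s)=\sum_{z\sim y}\mathbb E_U^b\big[V'_{\{y,z\}}(\phi_z-s)\big],\tag{4.5}$$

where $b$ consists of the given values on $K\cup(\Pi\setminus\{y\})$ and of $b_y=s$. Let $h-1\le s<h$, and write $V=V_{\{y,z\}}$. The function $V'$ is odd, increasing and $\kappa$-Lipschitz.

If $z\in K$, the corresponding term is at most $\kappa(M+1)$, because $y\notin\Gamma$. If $z\in\Pi$, it is at most $\kappa$. If $z\in U$, we use that $b\le h$ on $\partial U$. By (2.2), the term is then at most

$$\mathbb E_U^h[V'(\phi_z-s)]\le\mathbb E_U^h[V'(\phi_z-h)]+\kappa=\kappa,$$

where the last expectation vanishes by symmetry.

Thus $(\log q)'\le2d\kappa(M+1)=1/(6\delta)$ on $[h-1,h)$. Since $6\delta\le1$, it follows that

$$\int_{h-6\delta}^{h-2\delta}q(s)\,ds\ge\big(e^{-1/3}+e^{-2/3}\big)\int_{h-2\delta}^hq(s)\,ds\ge\int_{h-2\delta}^hq(s)\,ds.$$

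This implies (4.4). □

The mean inside the wall is a nonlinear function of the boundary values. We handle this by dominating these values with a random boundary condition that is symmetric about $h-\delta$, except on $\Gamma$.

PROPOSITION 4.2. *On $D$, for every $x\in U$,*

$$\mathbb E_\Lambda[\phi_x\mid\mathcal G]\le h-\delta+\delta\sup_a\mathbf P_x^a[X_{H_\Pi}\in\Gamma].\tag{4.6}$$

PROOF. Under $\nu$, reveal the indicators of the events $\{\phi_y\le h-2\delta\}$, $y\in\Pi\setminus\Gamma$, one at a time. By Lemma 4.1, each has conditional probability at least $\frac12$ given the previous ones. We can therefore couple $\phi$ with independent uniform signs $(\varepsilon_y)_{y\in\Pi\setminus\Gamma}$ in such a way that $\varepsilon_y=-1$ implies $\phi_y\le h-2\delta$.

Set $\varepsilon_y=0$ on $\Gamma$, and define two boundary conditions on $\Pi$ by

$$b'=h-\delta+\delta\varepsilon,\qquad b=b'+\delta1_\Gamma.$$

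Then $\phi\le b$ on $\Pi$. Given $\phi|_\Pi$, the field in $U$ has law $\mu_U^\phi$. By (2.2), the left-hand side of (4.6) is thus at most the average of $m_U^b(x)$ over $\varepsilon$. Lemma 2.1 gives

$$m_U^b(x)\le m_U^{b'}(x)+\delta\sup_a\mathbf P_x^a[X_{H_\Pi}\in\Gamma].$$

Finally, $\varepsilon$ and $-\varepsilon$ have the same law. By (2.1), the average of $m_U^{b'}(x)$ equals $h-\delta$. □

The remaining step is an exponential Chebyshev bound, like the one used at negative levels in [21].

PROOF OF THEOREM 1.2. Let $F$ be the event that $D$ occurs and $\Gamma$ is not $N$-exposed. Then $F\in\mathcal G$. Since $\Gamma\subseteq\Sigma_M$,

$$D\setminus F\subseteq\{\Sigma_M\text{ is }N\text{-exposed}\}.\tag{4.7}$$

Let $\bar\phi$ be the average of $\phi$ over $B_{N/2}$. On $F$, Proposition 4.2 gives

$$\mathbb E_\Lambda[\bar\phi\mid\mathcal G]\le h-\delta/2=-\delta/4.$$

By the conditional Jensen inequality, (2.3) and (2.4), we obtain for $t>0$

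$$e^{t\delta/4}\mu_\Lambda[F]\le\mathbb E_\Lambda\big[e^{-t\bar\phi}\big]\le\exp\{ct^2N^{2-d}\}.$$

Optimizing over $t$ yields $\mu_\Lambda[F]\le\exp\{-c\delta^2N^{d-2}\}$. Together with (4.7), this proves (1.9). □

**5. Geometric lemmas.** The three lemmas of this section are deterministic. The first shows that a wall is present at every scale around each of its sites. It plays the role of the geometric lemmas in Section 5 of [22].

LEMMA 5.1. *Let $\Pi$ be the wall of an enclosure $I$ of $B_N$, and let $y\in\Pi$. Then $|y|\ge N$, and*

$$\Pi\cap S(y,i)\ne\varnothing\qquad\text{for all integers }1\le i\le|y|.\tag{5.1}$$

PROOF. The site $y$ has a neighbor outside $I\supseteq B_N$, so $|y|\ge N$. The set $I$ is connected and contains both $y$ and $0$, so it meets $S(y,i)$. The set $I^c$ is connected, is unbounded and contains a neighbor of $y$, so it meets $S(y,i)$ too. The sphere $S(y,i)$ is itself connected. It therefore contains a site of $I$ with a neighbor in $I^c$. □

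Fix an integer $\ell_0\ge1$, and let $\ell_j=16^j\ell_0$. We call a finite set $W$ *$k$-thick* if

$$|W\cap B(x,\ell_j)|\ge2^j\qquad\text{for all }x\in W\text{ and }1\le j\le k.\tag{5.2}$$

The empty set is $k$-thick. We call a set *$j$-sparse* if each of its subsets of diameter at most $\ell_j$ has fewer than $2^j$ points.

Sorting random defects by the scale at which they become isolated is an idea of Gács; see [10]. The following variant keeps track of cardinalities.

LEMMA 5.2 ($k\ge1$). *Every finite set $\Sigma$ is a disjoint union $W\cup Y_1\cup\dots\cup Y_k$, where $W$ is $k$-thick and each $Y_j$ is $j$-sparse.*

PROOF. Start with $W=\Sigma$ and all $Y_j$ empty. As long as (5.2) fails for some $x\in W$ and $j\le k$, move one such $x$ from $W$ to the corresponding $Y_j$. The procedure ends with a $k$-thick set $W$.

Let $A\subseteq Y_j$ be nonempty with diameter at most $\ell_j$, and let $x$ be the first point of $A$ that was moved. Just before that step, $A$ was contained in $W\cap B(x,\ell_j)$, which had fewer than $2^j$ points. □

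LEMMA 5.3 ($L\ge2$, $k\ge1$, $2^k\ge\log L$, $n\ge1$). *The number of $k$-thick subsets of $B_L$ with $n$ points is at most $\exp\{c(\ell_0)n\}$.*

PROOF. For each $j$, partition $\mathbb Z^d$ into cubes of side $\ell_j$, in such a way that the partitions are nested. Let $W$ be $k$-thick with $n$ points, and let $n_j$ be the number of cubes of side $\ell_j$ that meet $W$. By (5.2), the block of $3^d$ cubes centered at any such cube contains at least $2^j$ points of $W$. Each point lies in $3^d$ such blocks, so

$$n_j\le3^d2^{-j}n,\qquad1\le j\le k.\tag{5.3}$$

We specify $W$ from the top scale down. For the cubes of side $\ell_k$ that meet $W$, the number of choices is at most

$$\big((2L+1)^d+1\big)^{3^d2^{-k}n}\le e^{cn}.$$

Given the cubes of side $\ell_j$, $j\ge2$, there are at most $2^{16^dn_j}$ choices for those of side $\ell_{j-1}$. Given the cubes of side $\ell_1$, there are at most $2^{\ell_1^dn_1}$ choices for $W$. By (5.3), $\sum_jn_j\le3^dn$, and the claim follows. □

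**6. The large deviations estimate.** It remains to bound the last term in (1.9).

THEOREM 6.1 ($d\ge3$). *There is an $M\ge1$, depending only on $d$ and $\kappa$, such that for all $N\ge c$ and all finite $\Lambda$,*

$$\mu_\Lambda[\Sigma_M\text{ is }N\text{-exposed}]\le\exp\{-c'N^{d-2}\}.\tag{6.1}$$

We first deduce the main result from this estimate.

PROOF OF THEOREM 1.1. Take $M$ from Theorem 6.1, and let $h_0=\delta/4$ with $\delta$ as in Theorem 1.2. Together, these theorems give

$$\mu_\Lambda[D^{h_0}_{N,R}]\le\exp\{-c''N^{d-2}\}\qquad\text{for }c\le N<R\text{ and }\Lambda\supseteq B_R.\tag{6.2}$$

The event $D^{h_0}_{N,R}$ is open and depends on finitely many sites. By the portmanteau theorem, (6.2) also holds for $\mu$. These events increase with $R$, and $D_N^h\subseteq D_N^{h_0}$ for $h\le h_0$. This proves the upper bound in (1.5).

The closure of $D^{h-1}_{N,2N}$ is contained in $D^h_{N,2N}$. Hence Proposition 3.2, applied at level $h-1$, gives the lower bound in (1.5). In the same way, Lemma 3.1 gives $\mu[D^{h_1+1}_{N,2N}]\to1$, so that $h_*\le h_1+1$.

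Finally, $\mu[D_N^{h_0}]\to0$ shows that $\{\phi\ge h_0\}$ has an infinite component $\mu$-almost surely. By symmetry, so does $\{\phi\le-h_0\}$. □

The proof of Theorem 6.1 requires two more lemmas. The first says that a single site of a wall receives only a small part of the harmonic measure carried by its neighborhood. It is a local version, valid in all environments, of Kesten's estimates on harmonic measure [14].

LEMMA 6.2. *There are an integer $c_1\ge2$ and a constant $c_2$ with the following property. Let $\Pi$ be the wall of an enclosure of $B_N$, let $x\in B_{N/2}$ and $y\in\Pi$, and let $r$ be an integer with $2\le r\le|y|/2$. Then, in every environment,*

$$\mathbf P_x^a[X_{H_\Pi}=y]\le c_2\,r^{-1/2}\,\mathbf P_x^a\big[|X_{H_\Pi}-y|\le c_1r\big].\tag{6.3}$$

PROOF. By Lemma 5.1, we can choose $w_i\in\Pi\cap S(y,i)$ for $1\le i\le r$. For any site $z$, we have $|z-w_i|\ge\big||z-y|-i\big|$. Since $d\ge3$, (2.5) gives

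$$\sum_{i=1}^rg^a(z,w_i)\le c\log r.\tag{6.4}$$

Let $T$ be the exit time from $B(y,c_1r)$, and let $z\in S(y,r)$. By (2.5) and the strong Markov property at $T$,

$$\mathbf E_z^a\int_0^T1\{X_t=w_i\}\,dt\ge c(1+2r)^{2-d}-c'((c_1-1)r)^{2-d}\ge c''r^{2-d},$$

once $c_1$ is fixed large enough. We sum over $i$ and apply (6.4) at the first visit to $\{w_1,\dots,w_r\}$. This yields

$$\mathbf P_z^a[H_\Pi<T]\ge\frac{c\,r^{3-d}}{\log r}\ge c'r^{5/2-d}.\tag{6.5}$$

Now let $\rho_1<\tau_1<\rho_2<\tau_2<\cdots$ be the successive entrances to $B(y,r)$ and exits from $B(y,c_1r)$, as long as they are finite. Since $|x-y|\ge|y|/2\ge r$, we have $X_{\rho_n}\in S(y,r)$ whenever $\rho_n<\infty$. Note also that $H_\Pi<\infty$ almost surely.

If $X_{H_\Pi}=y$, then for some $n$ we have $\rho_n\le H_\Pi$ and the walk visits $y$ after time $\rho_n$. By (2.6),

$$\mathbf P_x^a[X_{H_\Pi}=y]\le c\,r^{2-d}\sum_{n\ge1}\mathbf P_x^a[\rho_n\le H_\Pi].$$

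On the other hand, the events $\{\rho_n\le H_\Pi<\tau_n\}$ are disjoint, and each implies $|X_{H_\Pi}-y|\le c_1r$. By (6.5),

$$\mathbf P_x^a\big[|X_{H_\Pi}-y|\le c_1r\big]\ge c'r^{5/2-d}\sum_{n\ge1}\mathbf P_x^a[\rho_n\le H_\Pi].$$

The last two displays give (6.3). □

Although the field is strongly correlated, its steep sites satisfy a product bound.

LEMMA 6.3 ($M>0$, $W$ finite).

$$\mu_\Lambda[W\subseteq\Sigma_M]\le\big(2d\,e^{-M^2/(2\kappa)}\big)^{|W|}.\tag{6.6}$$

PROOF. Let $n=|W|$. There are $(2d)^n$ ways to assign a neighbor $x'$ to each $x\in W$. Fix one of them, and consider the event that $\phi_{x'}-\phi_x>M$ for all $x\in W$. This event is empty unless the $n$ edges $\{x,x'\}$ are distinct.

If they are distinct, define $f$ by $\langle f,u\rangle=\sum_{x\in W}(u_{x'}-u_x)$. The Cauchy–Schwarz inequality gives $\|f\|_\Lambda^2\le n$. By (2.3),

$$\mu_\Lambda[\langle f,\phi\rangle>Mn]\le e^{-M^2n/(2\kappa)}.$$

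A union bound over the assignments proves (6.6). □

PROOF OF THEOREM 6.1. We first fix the scales. Let $r_0\ge64c_2^2$ be a positive integer, and set

$$r_j=16^jr_0,\qquad\ell_j=2c_1r_j.$$

Thickness and sparseness refer to these scales, which depend only on $d$ and $\kappa$. For $i\ge0$, consider the shell

$$A_i=\{y:\ 2^iN\le|y|<2^{i+1}N\},$$

and let $k_i$ be the largest integer with $\ell_{k_i}\le2^{i-1}N$. Then $2^{k_i}\ge c(2^iN)^{1/4}$. Hence, for $N\ge c$ and all $i$, we have $k_i\ge1$ and $2^{k_i}\ge\log(2^{i+1}N)$. By Lemma 5.3, there is a constant $c_3$ such that $A_i$ has at most $e^{c_3n}$ subsets that are $k_i$-thick and have $n$ points.

By (2.6), there is a constant $c_4$ such that, in every environment,

$$\mathbf P_x^a[X\text{ visits }y]\le c_4(2^iN)^{2-d},\qquad x\in B_{N/2},\ y\in A_i.\tag{6.7}$$

Let $\theta=1/(16c_4)$, and choose $M\ge1$ so large that

$$2d\,e^{-M^2/(2\kappa)}\le e^{-c_3-1}.$$

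Let $\mathcal B$ be the event that, for some $i\ge0$, the set $\Sigma_M\cap A_i$ has a $k_i$-thick subset with at least $\theta2^{i/2}N^{d-2}$ points. By Lemma 6.3 and a union bound,

$$\mu_\Lambda[\mathcal B]\le\sum_{i\ge0}\ \sum_{n\ge\theta2^{i/2}N^{d-2}}e^{-n}\le\exp\{-c'N^{d-2}\}\qquad\text{for }N\ge c.\tag{6.8}$$

It remains to show that $\Sigma_M$ is not $N$-exposed on $\mathcal B^c$. Fix an enclosure of $B_N$ with wall $\Pi$, an environment $a$ and a site $x\in B_{N/2}$. By Lemma 5.1, $\Pi$ is contained in the union of the shells. Using Lemma 5.2, write

$$\Sigma_M\cap A_i=W_i\cup Y_{i,1}\cup\dots\cup Y_{i,k_i},$$

where $W_i$ is $k_i$-thick and $Y_{i,j}$ is $j$-sparse.

Consider first the thick parts. On $\mathcal B^c$, we have $|W_i|<\theta2^{i/2}N^{d-2}$. Since $d\ge3$, (6.7) gives

$$\mathbf P_x^a\Big[X_{H_\Pi}\in\bigcup_iW_i\Big]\le c_4\theta\sum_{i\ge0}2^{i/2}2^{-i(d-2)}\le4c_4\theta=\frac14.\tag{6.9}$$

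For the sparse parts, fix $j\ge1$, and let $Y_j$ be the union of the sets $Y_{i,j}$ over all $i$ with $k_i\ge j$. A ball of radius $c_1r_j$ has diameter $\ell_j$. Suppose that it meets $Y_j$, and let $i$ be the smallest index such that it meets $Y_{i,j}$. As $\ell_j\le2^{i-1}N$, the ball does not meet any $A_{i'}$ with $i'\ge i+2$. It therefore contains at most $2^{j+1}$ points of $Y_j$.

Every $y\in Y_{i,j}$ satisfies $2\le r_j\le\ell_j\le|y|/2$. We can thus apply Lemma 6.2 with $r=r_j$ to each $y\in Y_j\cap\Pi$. Summing over these sites, we obtain

$$\mathbf P_x^a[X_{H_\Pi}\in Y_j]\le c_2r_j^{-1/2}\,\mathbf E_x^a\big[|Y_j\cap B(X_{H_\Pi},c_1r_j)|\big]\le c_2r_j^{-1/2}2^{j+1}\le2^{-j-2},\tag{6.10}$$

where the last step uses $r_0\ge64c_2^2$. The sum of these bounds over $j\ge1$ is $\frac14$. Together with (6.9), this shows that $\mathbf P_x^a[X_{H_\Pi}\in\Sigma_M]\le\frac12$.

The enclosure, the environment and $x$ were arbitrary. Hence $\Sigma_M$ is not $N$-exposed on $\mathcal B^c$, and (6.1) follows from (6.8). □

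REMARK 6.4. (1) Theorem 1.1 also holds for some nonconvex potentials. Suppose that each $e^{-V_e}$ is a mixture of functions $e^{-V}$, where all the $V$ satisfy (1.1) with the same $\kappa$. An example is the mixture of two Gaussians studied in [1]. Then $\mu_\Lambda$ is an average of measures with edge-dependent potentials satisfying (1.1). The bounds (2.3), (3.1), (3.2) and (6.2) are uniform over such potentials, so they hold for the average, and the proof of Theorem 1.1 applies.

(2) Suppose instead that the $V_e$ are even, convex, nonconstant and $L$-Lipschitz, as for $V_e(t)=|t|$. Assume also that the field is localized, in the sense that $\sigma^2=\sup_\Lambda\mathbb E_\Lambda[\phi_0^2]<\infty$. The logarithm of the density $q$ in Lemma 4.1 is then $2dL$-Lipschitz. Hence (4.4) holds at every site of the wall with $\delta=1/(12dL)$, and Proposition 4.2 holds with $\Gamma=\varnothing$, without using Lemma 2.1. For $h<\delta$ and $D=D^h_{2,R}$, this gives

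$$(\delta-h)\mu_\Lambda[D]\le-\mathbb E_\Lambda[\phi_01_D]=\mathbb E_\Lambda[\phi_01_{D^c}]\le\sigma\,\mu_\Lambda[D^c]^{1/2}.$$

Thus $\mu_\Lambda[D^c]$ is bounded away from zero, uniformly in $\Lambda$ and $R$. Since $D^c$ is closed, the same holds under $\mu$, and so $h_*\ge\delta>0$.

(3) We do not treat potentials with superquadratic growth, such as $t^2+t^4$. For these, the conductances in Lemma 2.1 are unbounded and (2.5) is not available uniformly over environments.
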